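\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\counterwithin{section}{part}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathcal F}\def\x{\mathbf x}\def\e{\epsilon}\def\th{\vartheta}
\def\tt{\mathfrak t}\def\nil{\mathsf n}\def\SS{\mathbb S}
\def\val{\operatorname{val}}\def\ini{\operatorname{in}}
\def\Hom{\operatorname{Hom}}\def\speed{\operatorname{SPEED}}

\title{Total positivity of linear recurrences in cluster algebras}
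\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Galashin and Pylyavskyy classified the bipartite quivers whose $T$-systems can satisfy linear recurrences. They conjectured that the coefficients of these recurrences are positive in every cluster and form totally positive sequences. We show that this holds for any cluster automorphism whose orbits satisfy linear recurrences, provided that a reddening sequence exists: after passing to a power, all Toeplitz minors of the coefficients are nonnegative integer combinations of theta functions. We deduce their conjectures for all $19$ families of the classification, including soliton resolution for real initial data. We also consider framed $G$-local systems on a surface with at least two punctures. We prove that the trace of the monodromy along an essential closed curve, with arbitrary self-intersections, is a positive Laurent polynomial in every cluster, as conjectured by Ishibashi and Oya.
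\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $Q$ be a connected quiver with vertex set $V$, and let $\e:V\to\{0,1\}$ be a coloring in which every arrow joins vertices of different colors. The arrows starting at color $0$ form an undirected graph $\Gamma$, and the other arrows form an undirected graph $\Delta$. The quiver is \emph{recurrent} if the adjacency matrices $A_\Gamma$ and $A_\Delta$ commute. Its \emph{$T$-system} then consists of the cluster variables $T_v(t)\in\Q(\x)$, for $t\equiv\e_v\pmod 2$, given by
\[T_v(t+1)T_v(t-1)=\prod_{(u,v)\in\Gamma}T_u(t)+\prod_{(u,v)\in\Delta}T_u(t),\qquad T_v(\e_v)=x_v.\]
We say that $Q$ has \emph{affine $\boxtimes$ finite type} if the components of $\Gamma$ are affine $ADE$ diagrams and the components of $\Delta$ are finite $ADE$ diagrams.

Consider a linear recurrence of minimal order,
\[a_{n+s}-J_1a_{n+s-1}+\dots+(-1)^sJ_sa_n=0,\]
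whose terms lie in a cluster algebra. Put $J_0=1$, and $J_k=0$ for $k<0$ and $k>s$. We call the recurrence \emph{totally positive} if every minor of the Toeplitz matrix $(J_{j-i})$ is a Laurent polynomial with nonnegative coefficients in every cluster.

Galashin and Pylyavskyy \cite{GP} proved that a non-periodic $T$-system can satisfy linear recurrences only in affine $\boxtimes$ finite type, and they sorted the quivers of this type into $19$ families. They conjectured that the recurrences exist, have positive coefficients in every cluster, are totally positive, and have positive real roots. They also made conjectures on their symmetries and on tropical solitons. Positivity in every cluster and total positivity were left open even in type $\hat A\otimes A$.

Linear recurrences were found for affine quivers in \cite{ARS,KS} and for type $\hat A\otimes A$ in \cite{P}. For $Q$-systems, Lee \cite{Lee} described their roots by Weyl-invariant sets of weights. The positivity results closest to ours involve a single pair of roots $\lambda^{\pm1}$. There $\lambda^k+\lambda^{-k}$ is a canonical basis element: see \cite{SZ} for rank two, \cite{RS} for acyclic affine type, and Mandel and Qin \cite{MQ} for loops on surfaces. The idea of studying theta functions by iterating a Dehn twist appears in \cite{MQ}. For groups of higher rank, traces of monodromies are known to be positive in the special clusters attached to triangulations \cite{FG,IO}. Positivity in all clusters is conjectured in \cite[Conjecture~3]{IO}.

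In Part~\ref{part:general} we prove that total positivity is forced by the existence of the recurrences. Suppose that there is a reddening sequence and that all orbits of a cluster automorphism satisfy linear recurrences. Then, after passing to a power, all these recurrences are totally positive (Corollary~\ref{cor:tp}). The reason is that the Galois group of their roots is a finite reflection group, and the sum of the conjugates of a root is a theta function (Theorem~\ref{thm:main}).

In Part~\ref{part:T} we apply this to quivers of affine $\boxtimes$ finite type. The existence of the recurrences is a preliminary step, for which we give a short counting argument. We then obtain all the conjectures of \cite{GP}, namely Conjectures 3.5.3, 3.6.1--3.6.7 and 4.4.1--4.4.3 (Sections~\ref{sec:pos} and~\ref{sec:sol}). The proofs use the classification only to name the reflection group.

In Part~\ref{part:traces} we combine Part~\ref{part:general} with a covering argument. This proves the conjecture of \cite{IO} on traces for all essential closed curves on surfaces without boundary that have at least two punctures (Theorem~\ref{thm:trace}). We do not treat the other half of that conjecture, which concerns Wilson lines.

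\part{Linear recurrences and theta functions.}\label{part:general}

\section{Preliminaries}

\subsection{Seeds}
A \emph{seed} consists of a lattice $K$ with a skew-symmetric form $\{\cdot,\cdot\}:K\times K\to\Q$, vectors $e_1,\dots,e_r$ that extend to a basis of $K$, and positive integers $d_i$ with $d_i\{e_i,K\}\subset\Z$. Let $\F$ be the fraction field of the group ring $\Q[K]$, whose monomials we denote by $z^k$. Write $[a]_+=\max(a,0)$. \emph{Mutation} at $i$ produces new vectors and new monomials
\begin{equation}\label{eq:mut}
e_i'=-e_i,\qquad e_j'=e_j+[d_i\{e_i,e_j\}]_+e_i\ \ (j\ne i),\qquad z'^{\,k}=z^k(1+z^{e_i})^{-d_i\{e_i,k\}}.
\end{equation}
Let $U\subset\F$ be the ring of functions that are Laurent polynomials after every sequence of mutations. This setting includes cluster Poisson varieties and cluster algebras with principal coefficients.

A \emph{cluster automorphism} is given by a sequence of mutations, ending with vectors $e_i'$ and monomials $z'^{\,k}$, and an isometry $L$ of $K$ that takes the $e_i$ to the $e_i'$ in some order preserving the $d_i$. It acts on $\F$ by $\phi(z^k)=z'^{\,Lk}$. A \emph{reddening sequence} is a sequence of mutations after which all $c$-vectors are negative.

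\subsection{Theta functions}
Let $N=\bigoplus\Z e_i$. Let $N^+$ be the set of nonzero $\beta=\sum b_ie_i$ with all $b_i\ge0$, and call $|\beta|=\sum b_i$ the \emph{degree} of $\beta$. A series $z^k(1+\sum_{\beta\in N^+}c_\beta z^\beta)$ is \emph{pointed at $k$}. The pointed series span a ring $\widehat R$. For two series pointed at the same vector, $\equiv_d$ means that the $c_\beta$ agree for $|\beta|\le d$.

Each $k\in K$ defines a point $\bar k$ of $\Hom(N,\R)$ by $\bar k(\beta)=\{\beta,k\}$. A point $p$ of this space is \emph{generic} if $p(\beta)\ne0$ for all $\beta\in N^+$. The \emph{positive orthant} is given by $p(e_i)>0$ for all $i$. We use the following results of Gross, Hacking, Keel and Kontsevich; see \cite[Theorems 0.3, 1.12, 1.13, 3.5 and Proposition 0.14]{GHKK}.

\begin{theorem}\label{thm:GHKK}\leavevmode
\begin{enumerate}
\item There is a collection of \emph{walls} in $\Hom(N,\R)$. A wall is a rational polyhedral cone of codimension one in a hyperplane $\beta^\perp$, $\beta\in N^+$, with a function $F\in1+z^\beta\Z_{\ge0}[[z^\beta]]$. The hyperplane $e_i^\perp$ is a wall with function $1+z^{e_i}$. Up to any given degree, only finitely many walls are nontrivial.

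Crossing a wall towards the side where $\beta$ is negative acts on $\widehat R$ by $z^m\mapsto z^mF^{b\{\beta,m\}}$, where $b>0$ depends only on $\beta$. The composite along a path depends only on its endpoints. We write $f\mapsto f_p$ for the composite from the positive orthant to a generic point $p$.
\item For each $k\in K$ there is a series $\th_k$ pointed at $k$, such that for $p$ in general position $(\th_k)_p$ is the sum of the last monomials of all \emph{broken lines} for $k$ ending at $p$. Such a line is a piecewise linear path $(-\infty,0]\to\Hom(N,\R)$. Each segment carries a monomial $cz^m$ and has velocity $-\bar m$. The first segment carries $z^k$. At a bend, which must lie on a wall, $cz^m$ is replaced by a term of $cz^mF^{b|\{\beta,m\}|}$. If $\bar k$ lies in the closed positive orthant, then $\th_k=z^k$.
\item If there is a reddening sequence, then the $\th_k$ form a basis of $U$ with nonnegative integer structure constants. They are Laurent polynomials with nonnegative integer coefficients in every seed. The basis does not depend on the seed: under mutation at $i$, the label $k$ changes to $k'=k+[d_i\{e_i,k\}]_+e_i$.
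\end{enumerate}
\end{theorem}

From now on we assume that there is a reddening sequence. A cluster automorphism then permutes the theta functions, and we write $\phi\th_k=\th_{\phi k}$. The map $k\mapsto\phi k$ commutes with multiplication by positive integers.

For a Laurent polynomial $f$, let $\deg_kf$ be the maximum of $\{m,k\}$ over its exponents $m$. Then $-\deg_k$ extends to a valuation of $\F$. Taking initial forms in \eqref{eq:mut} shows that mutation carries $\deg_k$ to $\deg_{k'}$, with $k'$ as above. Hence
\begin{equation}\label{eq:deg}
\deg_{\phi k}(\phi f)=\deg_kf.
\end{equation}

\subsection{Linear recurrence sequences}
Over an algebraically closed field of characteristic zero, a linear recurrence sequence $(a_n)_{n\in\Z}$ has a unique expression $a_n=\sum_\rho c_\rho(n)\rho^n$ with nonzero polynomials $c_\rho$. The numbers $\rho$ are its \emph{roots}. A \emph{Hahn field} is a field of series with complex coefficients and well-ordered support in a divisible subgroup of $\R$. It is algebraically closed, and its valuation is the least exponent.

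\begin{lemma}\label{lem:rec}
Let $(a_n)$ be a nonzero linear recurrence sequence.
\begin{enumerate}
\item[(a)] If a valuation is bounded below on the $a_n$ with $n\ge0$, then it is nonnegative on all roots.
\item[(b)] Over a Hahn field, let $\ell$ be the least valuation of a root. Then $\val(a_n)-n\ell$ is constant along some arithmetic progression tending to $+\infty$. If $a_n\to c\ne0$, then all roots of $a_n-c$ have positive valuation.
\item[(c)] Let $a_n=b_nc_n$, where $b$ and $c$ are linear recurrence sequences and $b$ never vanishes. Any group containing the roots of $a$ and $b$ contains the roots of $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A suitable combination of shifts of $(a_n)$ is a nonzero multiple of $(\rho^n)$.

(b) We may assume $\ell=0$. The terms with $\val(\rho)>0$ tend to zero. The remaining terms add up to a nonzero sequence of series supported in one well-ordered set. Each coefficient of these series is a complex linear recurrence sequence in $n$. Take the least exponent whose coefficient is not identically zero. By the Skolem--Mahler--Lech theorem \cite{Lech}, this coefficient is nonzero along an arithmetic progression. The second claim follows by applying the first to $a_n-c$.

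(c) Split $c$ according to the cosets of the group. After multiplication by $b$, the pieces remain nonzero and remain in distinct cosets.
\end{proof}

\section{Integrable automorphisms have totally positive recurrences}

\begin{definition}
A cluster automorphism $\phi$ is \emph{integrable} if $(\phi^nf)_{n\in\Z}$ satisfies a linear recurrence over $\F$ for every $f\in U$. The roots of this sequence are the \emph{roots of $f$}. An element of $U$ is \emph{theta positive} if it is a nonnegative integer combination of theta functions.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\phi$ be an integrable cluster automorphism of a seed with a reddening sequence. Then there are a saturated sublattice $P\subset K$, a finite reflection group $W\subset GL(P)$, and an injective homomorphism $\nu\mapsto\lambda^\nu$ from $P$ to $\overline\F^{\,\times}$ with the following properties. Here $P_+$ is the set of points of $P$ in a certain closed chamber of $W$.
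\begin{enumerate}
\item The Galois group of $\F(\lambda^P)$ over $\F$ is $W$, acting by $w\lambda^\nu=\lambda^{w\nu}$.
\item After $\phi$ is replaced by any sufficiently divisible power, the roots of all elements of $U$ lie in $\lambda^P$.
\item For every $\mu\in P_+$ we have $\displaystyle\th_\mu=\sum_{\nu\in W\mu}\lambda^\nu$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proof}. We first draw the main consequence.

\begin{corollary}\label{cor:tp}
Let $S\subset P$ be a finite $W$-stable multiset, and write $\prod_{\nu\in S}(\zeta-\lambda^\nu)=\sum_j(-1)^jJ_j\zeta^{s-j}$. Then all minors of $(J_{j-i})$ are theta positive. When the $z^k$ take positive real values, the polynomial has only positive real roots.

In particular, for sufficiently divisible $D$ and every $f\in U$, the minimal recurrence of $(\phi^{Dn}f)$ is totally positive.
\end{corollary}
\begin{proof}
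By the dual Jacobi--Trudi identity, a nonzero minor is a skew Schur polynomial in the roots. It is therefore a $W$-invariant sum of elements $\lambda^\nu$, that is, a sum of orbit sums. These are theta functions by Theorem~\ref{thm:main}(3). A real polynomial $\sum J_j\zeta^j$ with a totally nonnegative Toeplitz matrix has only negative real zeros \cite{ASW}, which gives the second claim. The last claim follows from parts (1) and (2) of the theorem.
\end{proof}

The proof of the theorem also gives the following facts, which we need in Part~\ref{part:T}. A label is \emph{periodic} if its $\phi$-orbit is finite.

\begin{proposition}\label{prop:extra}
Replace $\phi$ by a sufficiently divisible power.
\begin{enumerate}
\item For every $k\in K$, the limit $\ell(k)=\lim_{n\to+\infty}\phi^nk/n$ exists and lies in $P_+$. These limits span $P_\Q$.
\item All elements of $P_+$ are periodic. If $g$ is periodic, then $\{P,g\}=0$ and $\{e_i,\ell(k)\}\{e_i,g\}\ge0$ for all $i$ and $k$.
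\item We have $w\mu-\mu\in N^+\cup\{0\}$ for $\mu\in P_+$ and $w\in W$.
\item Let $\mu,\mu_0\in P_+$, where $\mu_0$ has trivial stabilizer. Then every exponent $m$ of $\th_\mu-\sum_{\nu\in W\mu}z^\nu$ satisfies $\{m,\mu_0\}<0$.
\end{enumerate}
\end{proposition}

\section{Three lemmas on broken lines}

A generic point $p$ is \emph{$d$-close} to $k\in K$ if $p(\beta)$ has the sign of $\{\beta,k\}$ whenever $|\beta|\le d$ and $\{\beta,k\}\ne0$. Up to degree $d$, the segment between two such points crosses only walls with $\{\beta,k\}=0$, and these fix $z^k$. So there is a unique series $\lambda_k$ pointed at $k$ such that
\[(\lambda_k)_p\equiv_dz^k\qquad\text{for all $d$ and all $p$ that are $d$-close to $k$.}\]

The first lemma extends a limit formula used in rank two in \cite{Re}.

\begin{lemma}\label{lem:limit}
For all $k,\ell\in K$, the series $\lambda_\ell^{-n}\th_{k+n\ell}$ converge, degree by degree, to a series pointed at $k$. In particular, $\lambda_\ell=\lim_n\th_{k+(n+1)\ell}/\th_{k+n\ell}$.
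\end{lemma}
\begin{proof}
This is clear if $\bar\ell=0$. Otherwise, fix $d$ and ignore all terms of larger degree. Choose an open convex cone $\Omega$ around $\bar\ell$ so small that its generic points are $d$-close to $\ell$, and that each wall $\mathfrak d$ meeting $\Omega$ contains $\bar\ell$ and coincides in $\Omega$ with $\mathfrak d+\R\bar\ell$. Take $p\in\Omega$ in general position.

For large $n$, every exponent $m=k+n\ell+\beta$ with $|\beta|\le d$ has $\bar m\in\Omega$. So a broken line for $k+n\ell$, traced backwards from $p$, stays in $\Omega$. The walls in $\Omega$ are invariant under translation along $\bar\ell$, and they satisfy $\{\beta,\ell\}=0$. Hence $\gamma(t)\mapsto\gamma(t)-t\bar\ell$ is a bijection from broken lines for $k+n\ell$ to broken lines for $k+(n+1)\ell$, and it multiplies every monomial by $z^\ell$. Thus $z^{-n\ell}(\th_{k+n\ell})_p$ is eventually constant up to degree $d$. Since $(\lambda_\ell)_p\equiv_dz^\ell$, the lemma follows.
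\end{proof}

The second lemma comes from \cite[Section 6]{GHKK}.

\begin{lemma}\label{lem:coef}
Let $f=\sum a_k\th_k$, where $k$ runs over finitely many translates of $N^+\cup\{0\}$. If $d$ is large and $p$ is $d$-close to $g$, then $a_g$ is the coefficient of $z^g$ in $f_p$.
\end{lemma}
\begin{proof}
The ray $p+\R_{\ge0}\bar g$ meets no wall of degree at most $d$. So a broken line with last exponent $g$ and total bend of degree at most $d$ is straight.
\end{proof}

Call $\ell,g\in K$ \emph{compatible} if all exponents $\beta$ of $z^{-\ell}\lambda_\ell$ satisfy $\{\beta,g\}\le0$, and all exponents $\beta$ of $z^{-g}\lambda_g$ satisfy $\{\beta,\ell\}\le0$. This notion and the third lemma are modeled on the vanishing of the $E$-invariant and the $F$-invariant; compare \cite{AI,Cao}.

\begin{lemma}\label{lem:compat}
If $\ell$ and $g$ are compatible, then $(\lambda_\ell)_p\equiv_dz^\ell$ for every $p$ that is $d$-close to $\ell+g$. Moreover, $\{e_i,\ell\}\{e_i,g\}\ge0$ for all $i$.
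\end{lemma}
\begin{proof}
Work up to degree $d$, and take $p$ in general position. Consider the path
\[(1-u)\bar\ell+u\bar g+\varepsilon p,\qquad \eta\le u\le1-\eta,\qquad\text{where }0<\varepsilon\ll\eta\ll1.\]
It starts $d$-close to $\ell$ and ends $d$-close to $g$. Its midpoint lies on the same side as $p$ of every hyperplane $\beta^\perp$. It crosses $\beta^\perp$ exactly when $\{\beta,\ell\}\{\beta,g\}<0$, and then only once. Both claims follow if all these crossings are trivial.

Suppose they are not, and let $z^\beta$ be a nonconstant term of least degree in the functions of the walls crossed. Then $z^{\ell+\beta}$ occurs in the expansion of $\lambda_\ell$ at the end of the path. Now a segment from the positive orthant to the end of the path crosses only walls $\beta'^\perp$ with $\{\beta',g\}\le0$. So the hypothesis on the exponents of $\lambda_\ell$ still holds for that expansion, and $\{\beta,g\}\le0$. Reversing the path and using $\lambda_g$ gives $\{\beta,\ell\}\le0$. This contradicts $\{\beta,\ell\}\{\beta,g\}<0$.
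\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Order $K_\Q$ by an injective linear map to $\R$ that is positive on $N^+$. The Hahn field of series $\sum c_mz^m$, $m\in K_\Q$, contains $\widehat R$ and an algebraic closure of $\F$. We work in this field. Note that $\val(\th_k)=k$.

\subsection{The group of roots}
For $f\in U$, let $J_f$ be the monic polynomial of the minimal recurrence of $(\phi^nf)$. By uniqueness, $\phi$ fixes its coefficients. Let $\mathcal R$ be the set of all roots of all elements of $U$, and let $\Lambda$ be the group it generates.

In each seed, the $\phi^nf$ lie in the factorial ring $\Q[K]$. By Lemma~\ref{lem:rec}(a), applied in both directions of time, all elements of $\Lambda$ are integral over this ring. Therefore
\begin{equation}\label{eq:integral}
\F\cap\Q[\Lambda]\subset U.
\end{equation}

By Lemma~\ref{lem:rec}(c), the group $\Lambda$ is generated by the roots of finitely many elements of $U$ that generate its fraction field. The automorphism $\phi$ extends to $\F(\Lambda)$ and permutes these roots. Replacing $\phi$ by a power, we may assume that \emph{$\Lambda$ is torsion free and is fixed pointwise by an extension of $\phi$}. Let $W$ be the Galois group of $\F(\Lambda)$ over $\F$.

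The set $\mathcal R$ is the set of eigenvalues of $\phi$ on the domain $U[\Lambda]$. Indeed, if $\rho$ is a root of $f$, then applying $J_f(\zeta)/(\zeta-\rho)$ at $\zeta=\phi$ to $f$ gives an eigenvector. Conversely, if $u=\sum\gamma_jf_j$ with $\gamma_j\in\Lambda$ and $f_j\in U$ has eigenvalue $\rho$, then $\rho^nu=\sum\gamma_j\phi^nf_j$, so $\rho$ is a root of some $f_j$. It follows that $\mathcal R$ is closed under multiplication.

\begin{lemma}\label{lem:dom}
For each $k\in K$ there is $\ell(k)\in K$ such that $\phi^nk-n\ell(k)$ is constant for large $n$, and $\lambda_{\ell(k)}$ is the unique root of $\th_k$ of least valuation. Among the conjugates of any $\rho\in\mathcal R$, exactly one has least valuation, and it equals some $\lambda_{\ell(k)}$.
\end{lemma}
\begin{proof}
We have $\val(\phi^n\th_k)=\phi^nk$. By Lemma~\ref{lem:rec}(b), the labels $\phi^{n_0+Dj}k$, $j\ge0$, form an arithmetic progression for suitable $n_0$ and $D$. Let $\ell'$ be its difference. By Lemmas~\ref{lem:limit} and~\ref{lem:rec}(b), the sequence $\lambda_{\ell'}^{-j}\phi^{n_0+Dj}\th_k$ is a nonzero constant plus terms whose roots have positive valuation. Distinct elements of $\Lambda$ have distinct $D$th powers. Hence $\phi^n\th_k=c\rho^n$ plus terms whose roots have larger valuation. So $\phi^nk=\val(c)+n\val(\rho)$ for large $n$, and $\rho=\lambda_{\val(\rho)}$ by Lemma~\ref{lem:limit}.

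Now let $f=\sum a_k\th_k$ be a nonzero element of $U$, and let $\ell$ be the least $\ell(k)$ with $a_k\ne0$. Then $\lambda_\ell^{-n}\phi^nf$ converges to a nontrivial combination of series pointed at the vectors $\phi^nk-n\ell$ with $\ell(k)=\ell$. These vectors are distinct, so the limit is nonzero. Thus $\lambda_\ell$ is the unique root of $f$ of least valuation.

Finally, let $\rho$ be a root of $f$, and let $J$ be the largest monic factor of $J_f$ over $\F$ with $J(\rho)\ne0$. Its coefficients are fixed by $\phi$, and they lie in $U$ by \eqref{eq:integral}. The roots of $J(\phi)f\in U$ are exactly the conjugates of $\rho$. Apply the previous paragraph to this element.
\end{proof}

Choose finitely many elements of $\mathcal R$ that generate $\Lambda$. Let $\rho_0$ be a product of positive powers of all of them that has trivial stabilizer in $W$, and replace $\rho_0$ by its conjugate of least valuation. For any $\gamma\in\Lambda$ and large $n$, the element $\gamma\rho_0^n$ lies in $\mathcal R$ and has the least valuation among its conjugates. By Lemma~\ref{lem:dom} it equals some $\lambda_{\ell(k)}$. It follows that $\gamma$ is pointed at a vector of $K$, that $\val$ is injective on $\Lambda$, and that the $\ell(k)$ generate $\val(\Lambda)$.

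Put $P=K\cap\Q\val(\Lambda)$. The group $W$ acts faithfully on $P_\Q$. For $\nu\in P_\Q$, let $\lambda^\nu$ be the series with leading term $z^\nu$ that has a power in $\Lambda$. An automorphism of $\overline\F$ inducing $w\in W$ sends $\lambda^\nu$ to $\lambda^{w\nu}$ times a root of unity. Call $\mu\in P_\Q$ \emph{dominant} if it is the least element of $W\mu$, and let $P_+$ be the set of dominant elements of $P$. It contains all $\ell(k)$.

\subsection{Periodic labels}
If a nonzero element of $U$ is fixed by a power of $\phi$, then all labels in its theta expansion are periodic. Its valuation is one of these labels. Applying this to products of theta functions shows that a sum of periodic labels is periodic. Applying it to the sums of conjugates of elements of $\Lambda$ shows that all elements of $P_+$ are periodic.

\begin{lemma}\label{lem:per}
If $\ell=\ell(k)$ and $g$ is periodic, then $\{\ell,g\}=0$, and $\ell$ and $g$ are compatible.
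\end{lemma}
\begin{proof}
By \eqref{eq:deg}, the numbers $\deg_{\phi^nk}\th_g$ are bounded. Dividing by $n$ gives $\deg_\ell\th_g=0$, and so $\{g,\ell\}\le0$.

For $f\in U$, the numbers $\deg_g\phi^nf$ are also bounded. By Lemma~\ref{lem:rec}(a), any extension of $\deg_g$ is nonpositive on $\mathcal R$. Let $t_n\in U$ be the sum of the $n$th powers of the conjugates of $\lambda_\ell$. Then $\deg_gt_n\le0$. The leading term of $t_n$ is $z^{n\ell}$, so $\{\ell,g\}\le0$. Hence $\{\ell,g\}=0$.

Consequently $z^{-n\ell}t_n$ has leading term $1$ and is supported in the half-space $\{\cdot,g\}\le0$. Series with these two properties form a multiplicative group that is closed under limits. This group therefore contains $z^{-\ell}\lambda_\ell=\lim z^{-\ell}t_{n+1}/t_n$. In the same way, $z^{-ng}\th_{ng}$ is supported in $\{\cdot,\ell\}\le0$, because $ng$ is periodic. By Lemma~\ref{lem:limit}, so is $z^{-g}\lambda_g$.
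\end{proof}

Together with Lemma~\ref{lem:compat}, this proves parts (1) and (2) of Proposition~\ref{prop:extra}.

Fix $\mu_0\in P_+$ with trivial stabilizer and a point $p_+$ in general position in the positive orthant. For a periodic label $g$, put
\[\Phi_g(f)=\lim_{\varepsilon\to0^+}f_{p(\varepsilon)},\qquad p(\varepsilon)=\bar g+\varepsilon\bar\mu_0+\varepsilon^2p_+.\]
The limit stabilizes in each degree, and $\Phi_g$ is an automorphism of $\widehat R$.

\begin{lemma}\label{lem:mono}
We have $\Phi_g(\lambda^\nu)=z^\nu$ for all $\nu\in P$.
\end{lemma}
\begin{proof}
It suffices to treat $\nu=\ell(k)$, since these vectors span $P_\Q$. Fix $d$. For large $a$ and small $\varepsilon$, the point $p(\varepsilon)$ is $d$-close to $ag+\mu_0$. For large $n$, the vector $n\mu_0-\nu$ is dominant, so $g'=nag+n\mu_0-\nu$ is periodic. By Lemma~\ref{lem:per}, $\nu$ and $g'$ are compatible. Their sum is $n(ag+\mu_0)$, so Lemma~\ref{lem:compat} applies.
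\end{proof}

\subsection{Orbit sums}
Let $\mu\in P_+$, and choose $D>0$ with $D\mu\in\val(\Lambda)$. The orbit sum $t=\sum_{\nu\in W\mu}\lambda^{D\nu}$ lies in $U$ and is fixed by $\phi$. So $t=\sum a_g\th_g$, where all $g$ are periodic. By Lemmas~\ref{lem:coef} and~\ref{lem:mono}, $a_g$ is the coefficient of $z^g$ in $\Phi_g(t)=\sum_{\nu\in W\mu}z^{D\nu}$. Hence all $a_g$ are nonnegative, and $a_{D\mu}=1$.

Now apply $\Phi_0$. All $\Phi_0(\th_g)$ have nonnegative coefficients, so the exponents of $\Phi_0(\th_{D\mu})$ lie in $DW\mu$. A broken line for $\mu$ with last exponent $m$ gives a broken line for $D\mu$ with the same image and last exponent $Dm$, because the wall functions have nonnegative coefficients. So the exponents of $\Phi_0(\th_\mu)$ lie in $W\mu$. By Lemma~\ref{lem:mono},
\[\th_\mu=\sum_{\nu\in W\mu\cap K}c_\nu\lambda^\nu,\qquad c_\nu\ge0,\quad c_\mu=1.\]
The left side is Galois invariant, and the $\lambda^\nu$ are linearly independent over $\C$. Suppose that an automorphism sends $\lambda^\mu$ to $\zeta\lambda^{w\mu}$, with $\zeta$ a root of unity. Then $w\mu\in K$ and $c_{w\mu}=\zeta$, which forces $\zeta=1$. This proves part (3) of the theorem. It also proves part (1), since $P_+$ generates $P$. Part (2) holds by construction.

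The series $\Phi_0(\th_\mu)=\sum_{\nu\in W\mu}z^\nu$ is pointed at $\mu$, which gives Proposition~\ref{prop:extra}(3). The segment from $p_+$ to $\bar\mu_0+\varepsilon p_+$ crosses only walls with $\{\beta,\mu_0\}<0$. Since $\{P,\mu_0\}=0$, this gives Proposition~\ref{prop:extra}(4).

It remains to show that $W$ is a reflection group. Consider the rational polyhedral cone
\[\mathcal C=\Big\{\mu\in P_\R:\ w\mu-\mu\in\textstyle\sum_i\R_{\ge0}e_i\ \text{ for all }w\in W\Big\}.\]
By Proposition~\ref{prop:extra}(3), its rational points are the dominant vectors. So every rational orbit meets $\mathcal C$ exactly once. Hence the translates of $\mathcal C$ cover $P_\R$, and $w$ fixes $\mathcal C\cap w\mathcal C$ pointwise. Two translates that meet in codimension one therefore differ by a reflection. Any two translates are joined by a chain of such steps. Thus $W$ is generated by reflections, and $\mathcal C$ is a chamber. \qed

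\part{$T$-systems of affine $\boxtimes$ finite type.}\label{part:T}

\section{The Weyl group of a quiver}

Let $Q$ have affine $\boxtimes$ finite type, and let $C_1,\dots,C_m$ be the components of $\Gamma$. Let $\delta_i\in\Z_{\ge0}^V$ be the primitive vector supported on $C_i$ with $A_\Gamma\delta_i=2\delta_i$. For $v\in C_i$, put $\delta(v)=\delta_i(v)$ and $\kappa_v=2\delta(v)/|\delta_i|^2$, where $|\cdot|$ is the Euclidean norm. Since the adjacency matrices commute and are symmetric, there are integers $a_{ji}\ge0$ with
\begin{equation}\label{eq:a}
A_\Delta\delta_i=\sum_ja_{ji}\delta_j,\qquad a_{ij}|\delta_i|^2=a_{ji}|\delta_j|^2.
\end{equation}
Let $X$ be a lattice with basis $\varpi_1,\dots,\varpi_m$, let $X_+=\sum\Z_{\ge0}\varpi_i$, and put
\[\alpha_i=2\varpi_i-\sum_ja_{ji}\varpi_j.\]
All eigenvalues of $A_\Delta$ are less than $2$. So $a_{ii}<2$, and the $\alpha_i$ form a basis of $X_\Q$. Let $W(Q)$ be generated by the reflections $s_i$, where $s_i$ negates $\alpha_i$ and fixes $\varpi_j$ for $j\ne i$.

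By \cite[Corollary 2.1.5]{GP}, two components that form a double binding have $\{a_{ij},a_{ji}\}=\{1,c\}$, where $c$ is its scaling factor. A self binding has $a_{ii}=1$. So the families of \cite[Theorem 2.2.5]{GP} have the following groups.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
Family&(1): $\hat\Lambda\otimes\Lambda'$&(2)--(10)&(11)--(13), (16)&(14), (15), (17)--(19)\\\hline
Type of $W(Q)$&$\Lambda'$&$B_m$&$F_4$&$G_2$\\\hline
\end{tabular}
\end{center}

We write $a\asymp b$ if $a/b$ stays between two positive constants.

\begin{theorem}\label{thm:T}
Let $W=W(Q)$. There is a homomorphism $\nu\mapsto\xi^\nu$ from $X$ to the group of positive real analytic functions of $\x\in\R_{>0}^V$ with the following properties.
\begin{enumerate}
\item At every point, $\xi^{\alpha_i}>1$, and $T_v(t)\asymp\xi^{t\kappa_v\varpi_i}$ as $t\to+\infty$ for $v\in C_i$.
\item For $\mu\in X_+$, the orbit sum $H_\mu=\sum_{\nu\in W\mu}\xi^\nu$ is a conserved quantity of the $T$-system. It is a Laurent polynomial with nonnegative integer coefficients in every cluster.
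\item If $F\in\Q[X]$ and $F(\xi)$ is a rational function of $\x$, then $F$ is $W$-invariant.
\item For sufficiently divisible $D$, the minimal recurrence of $(T_v(t+Dn))_n$ over $\Q(\x)$ has characteristic polynomial $\prod_{\nu\in S_v}(\zeta-\xi^\nu)$. Here $S_v\subset X$ is a finite $W$-stable multiset that does not depend on $t$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:proofT}, after checking the hypotheses of Theorem~\ref{thm:main}.

\section{Linear growth}

Let $K$ have a basis $e_v,e_v^*$ $(v\in V)$. Take all $d_v=1$, and define
\[\{e_u,e_v\}=b_{uv}=(-1)^{\e_v}(A_\Delta-A_\Gamma)_{uv},\qquad\{e_u,e_v^*\}=\begin{cases}1,&u=v,\\0,&u\ne v,\end{cases}\qquad\{e_u^*,e_v^*\}=0.\]
Put $x_v=z^{e_v^*}$ and $y_v=z^{e_v}\prod_ux_u^{-b_{uv}}$. Then $U$ is the upper cluster algebra with principal coefficients $y_v^{\pm1}$. Setting all $y_v=1$ gives the seeds of $Q$ without coefficients.

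At step $t=1,2,\dots$ we mutate at all $v$ with $\e_v\not\equiv t\pmod2$. Let $c_v(t)$ be the vector of such a vertex just before this step. By \eqref{eq:mut}, these vectors solve the linear equation
\begin{equation}\label{eq:lin}
u(t+1)+u(t-1)=A_\Gamma u(t)
\end{equation}
with $c_v(0)=-e_v$ and $c_v(1)=e_v$. They are real roots of $\Gamma$. For $v\in C_i$, the dot product of $c_v(t)$ with $\delta_i$ is $(2t-1)\delta(v)$, so $c_v(t)\in N^+$ for $t\ge1$.

Two steps restore the exchange matrix. Let $L$ send the $e_v$ to the vectors obtained after two steps, and the $e_v^*$ to the dual basis of their span. This defines a cluster automorphism $\phi$. It sends each $y_v$ to a monomial in the $y_u$, and at $y=1$ it shifts the $T$-system by two units of time. Since the $c_v(t)$ are positive, $\phi^n(z^k)$ is pointed at $L^nk$ for $n\ge0$. Thus $\phi^nx_v=\th_{L^ne_v^*}$. The vectors $L^ne_v^*$, placed at time $\e_v+2n$, also solve \eqref{eq:lin}.

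Let $h$ be a common multiple of the affine Coxeter numbers of the $C_i$. For a family $u_v(t)$, let $\Sigma_i(t)$ be the sum of $\delta(v)u_v(t)$ over those $v\in C_i$ for which $u_v(t)$ is defined. By \cite[Proposition 4.1.4]{GP}, every solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:cox}
u_v(t+2h)-u_v(t)=2h\kappa_v\big(\Sigma_i(1)-\Sigma_i(0)\big)\qquad(v\in C_i).
\end{equation}
We embed $X$ in $K$ and define vectors $\hat\delta_i$ by
\[\varpi_i=-\sum_{v\in C_i}(-1)^{\e_v}\delta(v)e_v^*,\qquad\hat\delta_i=\sum_{v\in C_i}\delta(v)e_v.\]
Then $L\varpi_i=\varpi_i$, and \eqref{eq:cox} gives $L^h=1+\nil$, where
\[\nil e_v^*=2h\kappa_v\varpi_i,\qquad\nil e_v=(-1)^{\e_v}2h\kappa_v\hat\delta_i,\qquad\nil^2=0.\]

The next proof uses the way in which the tropical $Y$-system follows $\Gamma$ in one direction of time and $\Delta$ in the other, as in \cite{IIKKN}.

\begin{lemma}\label{lem:growth}
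The seed has a reddening sequence. For every $f\in U$, the exponents of $\phi^nf$ have norm $O(n)$ as $n\to+\infty$.
\end{lemma}
\begin{proof}
If we begin with the vertices of color $1$, then \eqref{eq:lin} holds with $\Delta$ in place of $\Gamma$. All components of $\Delta$ have the same Coxeter number $h'$ \cite[Corollary 1.1.9]{GP}. A sequence of $h'$ alternating steps is a reduced word for the longest element of the Weyl group of $\Delta$ \cite[Chapter V, \S6]{Bou}. So it is a reddening sequence.

Let $k=\sum_ve_v^*$, and let $k(t)$ be the label of $\th_k$ just before step $t$. The numbers $p_v(t)=\{c_v(t),k(t)\}$ satisfy
\[p(t+1)+p(t-1)=A_\Delta[p(t)]_+-A_\Gamma[-p(t)]_+,\qquad p_v(0)=-1,\quad p_v(1)=1.\]
For $1\le t\le h'$ they are heights of positive roots of $\Delta$, and we reach $p_v(h')=1$ and $p_v(h'+1)=-1$. From then on they are negatives of heights of positive roots of $\Gamma$. So $k(t)$ is eventually a constant $k'$, and $\phi^{-n}k=L^{-n}k'=O(n)$.

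By \eqref{eq:deg}, $\deg_k\phi^nx_v=O(n)$. The exponents of $\phi^nx_v$ have the form $L^ne_v^*+\beta$, and $\{L^ne_v^*+\beta,k\}=|\beta|$. So they have norm $O(n)$. The same holds for the monomials $\phi^ny_v$. The claim for general $f$ follows by clearing denominators, since Newton polytopes add under multiplication.
\end{proof}

\begin{proposition}\label{prop:int}
The automorphism $\psi=\phi^h$ is integrable.
\end{proposition}
\begin{proof}
Let $\ell_0=\sum\varpi_i$. By \eqref{eq:lin}, $\{c_v(t),\ell_0\}=-\delta(v)<0$ for all $t$. This has two consequences.

First, $\psi$ acts as $L^h$ on all labels in an open cone around $\ell_0$. So it fixes the points of $\ker\nil$ in this cone. Let $s=\dim\ker\nil$, and choose $s$ linearly independent fixed labels. Their theta functions generate a polynomial ring $Z$ of $\psi$-invariants.

Second, let $\ini(u)$ be the sum of the terms of $u$ on which $\{\cdot,\ell_0\}$ is largest. By \eqref{eq:mut}, $\ini(\psi u)$ is obtained from $\ini(u)$ by applying $L^h$ to the exponents.

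Suppose that $f,\psi f,\dots,\psi^{n-1}f$ are linearly independent over $Z$. Their combinations with coefficients of degree at most $R$ form a vector space of dimension $n\binom{R+s}{s}$. For a nonzero $u$ in this space, let $k$ be the lexicographically least exponent of $\ini(u)$. The number of possible vectors $k$ equals the dimension.

For each $t\ge0$, the vector $k+t\nil k$ is an exponent of $\psi^tu$. By Lemma~\ref{lem:growth}, these exponents have norm at most $Ct+O(1)$, where $C$ depends only on $f$. Hence $\|\nil k\|\le C$. Also $\|k\|\le C'R$ for large $R$, where $C'$ depends only on $Z$. There are at most $C''R^s$ such lattice points, with $C''$ independent of $n$. Letting $R\to\infty$ gives $n\le s!\,C''$.

So the $\psi^jf$ satisfy a linear relation over $Z$. Applying powers of $\psi$ turns it into a recurrence.
\end{proof}

\section{Proof of Theorem~\ref{thm:T}}\label{sec:proofT}

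Apply Theorem~\ref{thm:main} to $\psi$. In this section $W$ denotes the resulting group. We will see that it equals $W(Q)$.

\subsection{The lattice and the chamber}
By Proposition~\ref{prop:extra}(2), $P$ is orthogonal to $\ker\nil$. The form is nondegenerate and $L^h$ is an isometry, so $P$ lies in the image of $\nil$ on $K_\Q$. By \eqref{eq:a}, the monomial $\prod_{v\in C_i}y_v^{\delta(v)}$ has exponent $\eta_i=\hat\delta_i+\alpha_i$. The limits $\ell(k)$ for the $x_v$ are positive multiples of the $\varpi_i$. The limits for the $y_v$ are multiples of the $\eta_i$, of both signs. Hence
\[P=X\oplus\bigoplus_i\Z\eta_i,\qquad\varpi_i,\ \pm\eta_i\in P_+.\]
In particular $W$ fixes the $\eta_i$, and $\lambda^{\eta_i}=\th_{\eta_i}=z^{\eta_i}$. So $W$ acts faithfully on $X=P/\langle\eta_i\rangle$, where $\hat\delta_i=-\alpha_i$.

By Proposition~\ref{prop:extra}(2), every $\mu\in P_+$ satisfies $\{e_v,\varpi_i\}\{e_v,\mu\}\ge0$. Therefore the image of $P_+$ in $X$ is $X_+$. Let $s_i'$ be the reflection in the wall of $X_+$ opposite to $\varpi_i$, and put $\alpha_i'=\varpi_i-s_i'\varpi_i\in X$. By Proposition~\ref{prop:extra}(3), each $\alpha_i'$ is a nonnegative combination of the $\alpha_j$.

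\subsection{Growth at positive points}
For $\mu\in X_+$, let $H_\mu$ be the value of $\th_\mu$ at $y=1$. It is positive in every cluster. Sending the orbit sum of $\mu$ to $H_\mu$ defines a ring homomorphism $\Z[X]^W\to\Z[\x^{\pm1}]$. For $\x\in\R_{>0}^V$, the resulting character of $\Z[X]^W$ comes from a $W$-orbit in $\Hom(X,\C^\times)$. By Corollary~\ref{cor:tp}, this orbit lies in $\Hom(X,\R_{>0})$. Let $\xi$ be its unique \emph{dominant} point, meaning that $\xi^{\alpha_i'}\ge1$ for all $i$. Then $\xi^\mu\le H_\mu\le|W|\xi^\mu$.

Along each residue class of $t$ modulo $2h$, the values $T_v(t)$ with $t\ge0$ are specializations of $\th_{k+n\ell}$, where $\ell=2h\kappa_v\varpi_i$. The structure constants are nonnegative, so at a positive point
\[\th_{n\ell}/\th_{-k}\le\th_{k+n\ell}\le\th_k\th_{n\ell}.\]
This proves $T_v(t)\asymp\xi^{t\kappa_v\varpi_i}$. In particular, $\xi$ is determined by growth rates and is conserved.

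Let $Y_v(t)=\prod_{(u,v)\in\Delta}T_u(t)\big/\prod_{(u,v)\in\Gamma}T_u(t)$. By \eqref{eq:a}, $Y_v(t)\asymp\xi^{-t\kappa_v\alpha_i}$. Form the sums $\Sigma_i(t)$ for the family $\log T_v(t)$. The $T$-system gives
\begin{equation}\label{eq:convex}
\Sigma_i(t+1)+\Sigma_i(t-1)-2\Sigma_i(t)=\sum_{v\in C_i,\ \e_v\not\equiv t}\delta(v)\log(1+Y_v(t)).
\end{equation}
So $\Sigma_i$ is convex. It grows at most linearly, so its second differences tend to zero. Hence $Y_v(t)\to0$, which means that $\xi^{\alpha_i}>1$.

\subsection{The reflections}
Since the $\alpha_i$ span $X_\Q$, some integer combination $\mu_0$ of the $\hat\delta_i$ lies in $P_+$ and has trivial stabilizer. It pairs to zero with the exponents of the $y_v$. Substitute $x_v=u_vq^{\{e_v^*,\mu_0\}}$ with $u_v>0$, and let $q\to+\infty$. By Proposition~\ref{prop:extra}(4), $H_\mu$ tends to $\sum_{\nu\in W\mu}u^\nu$, where $u^\nu$ is the value of $z^\nu$ at $\x=u$. The orbit sums define a proper injective map on the set of dominant points. Therefore
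\begin{equation}\label{eq:dense}
\xi\longrightarrow u^+,
\end{equation}
where $u^+$ is the dominant conjugate of the point $\nu\mapsto u^\nu$.

So the values of $\xi$ are dense in the set of dominant points. As $\xi^{\alpha_j}>1$, each $\alpha_j$ is a nonnegative combination of the $\alpha_i'$. Thus the two bases span the same cone, and each $\alpha_i'$ is a positive multiple of some $\alpha_j$. The coefficient of $\varpi_i$ in $\alpha_i'$ is $2$, while $\alpha_j$ has a positive coefficient only at $\varpi_j$. Hence $j=i$, $s_i'=s_i$ and $W=W(Q)$.

For $\mu$ in the interior of $X_+$, the inequalities $\xi^{\alpha_i}>1$ show that $\xi^\mu$ is a simple root of $\prod_{\nu\in W\mu}(\zeta-\xi^\nu)$. So $\xi$ is real analytic. This completes the proof of (1) and (2).

If $F(\xi)$ is rational in $\x$, then by \eqref{eq:dense} the function $F(u^+)$ is rational in $u$. It equals $F(u)$ on an open set, hence everywhere. This proves (3).

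Finally, set $y=1$ in the recurrence given by Theorem~\ref{thm:main}(2). Its characteristic polynomial becomes a product of factors $\zeta-\xi^\nu$. The minimal polynomial over $\Q(\x)$ is a subproduct, and by (3) the corresponding multiset is $W$-stable. It does not depend on $t$ because its coefficients are conserved. This proves (4). \qed

\section{Positivity and symmetry}\label{sec:pos}

In \cite{GP} the step of the recurrence is chosen to make the recurrence minimal. Replacing the step by a multiple cannot increase the order, so we read this as saying that the step $D$ is sufficiently divisible. Let $J_0,\dots,J_s$ be the coefficients of the minimal recurrence at $v$. The first corollary gives Conjectures 3.6.1--3.6.5 of \cite{GP}.

\begin{corollary}
The $J_k$ are conserved quantities, and $J_0=J_s=1$. The recurrence is totally positive. In particular, the $J_k$ lie in the positive cone of the upper cluster algebra. For positive initial data, all roots are positive real numbers.
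\end{corollary}
\begin{proof}
As in Corollary~\ref{cor:tp}, every Toeplitz minor is a sum of functions $H_\mu$. The sum of the elements of $S_v$ is $W$-invariant and hence zero, so $J_s=1$.
\end{proof}

\begin{example}
For the middle slice of $A_3\otimes\hat A_{2n-1}$ and the step $2n$, the second coefficient is computed in \cite[Section 3.4]{GP} as
\[J_2=(H_1^2-2H_2)(H_3^2-2H_2)-1,\]
where $H_1,H_2,H_3$ are the Goncharov--Kenyon Hamiltonians. This formula does not show that $J_2$ is positive. By Corollary~\ref{cor:GK} below, the two factors are $H_{2\varpi_1}$ and $H_{2\varpi_3}$. So $J_2=H_{2\varpi_1+2\varpi_3}+3$.
\end{example}

Suppose that $Q$ is a tensor product $\hat\Lambda\otimes\Lambda'$ with $\Lambda'$ of type $A_m$, $D_m$ with $m$ odd, or $E_6$. Then we let $v\mapsto v^*$ and $i\mapsto i^*$ be induced by the involution of $\Lambda'$. In all other cases we put $v^*=v$ and $i^*=i$. The next corollary gives Conjectures 3.6.6 and 3.6.7.

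\begin{corollary}\label{cor:sym}
We have $S_{v^*}=-S_v$. Thus the recurrences at $v$ and $v^*$ have the same coefficients in opposite orders.
\end{corollary}
\begin{proof}
If the involution is trivial, then $-1\in W$ by the table above. Otherwise, for a suitable $c\in\{0,1\}$, the family $T_{v^*}(t+c)$ is again a solution of the $T$-system. Its initial values are obtained from $\x$ by a field automorphism that preserves positive points. By Theorem~\ref{thm:T}(1), this automorphism takes $\xi^{\varpi_i}$ to $\xi^{\varpi_{i^*}}$. The map $\varpi_i\mapsto\varpi_{i^*}$ is $-w_0$, where $w_0$ is the longest element of $W$. So $S_{v^*}=-w_0S_v=-S_v$.
\end{proof}

The last corollary gives Conjecture 3.5.3.

\begin{corollary}\label{cor:GK}
In type $A_m\otimes\hat A_{2n-1}$, number the slices from the top. The Goncharov--Kenyon Hamiltonian $H_r$ equals $H_{\varpi_r}$, and so it is positive in every cluster.
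\end{corollary}
\begin{proof}
By \cite[Theorem 3.2.5]{GP}, a sequence of values on the top slice, taken at times $t+jn$, satisfies the recurrence with polynomial $\zeta^{m+1}-H_1\zeta^m+H_2\zeta^{m-1}-\cdots$. Here $\kappa_v=1/n$, so at a positive point this is a positive sequence of size $\asymp\xi^{j\varpi_1}$. By Pringsheim's theorem, $\xi^{\varpi_1}$ is a root of the polynomial. By Theorem~\ref{thm:T}(3), so are all $m+1$ functions $\xi^\nu$ with $\nu\in W\varpi_1$. Their $r$th elementary symmetric function is $H_{\varpi_r}$.
\end{proof}

\section{Solitonic behavior}\label{sec:sol}

For $\tau\in\R^V$, the \emph{tropical $T$-system} is defined by
\[\tt_v(t+1)+\tt_v(t-1)=\max\big((A_\Gamma\tt(t))_v,(A_\Delta\tt(t))_v\big),\qquad\tt_v(\e_v)=\tau_v.\]
Form the sums $\Sigma_i(t)$ for this family. If $\Sigma_i(t)$ is affine for $\pm t\gg0$, we denote its slope with respect to $|t|$ by $\speed_i^\pm$. This agrees with the normalization in \cite[Corollary 4.2.3]{GP}. The following theorem gives Conjectures 4.4.1--4.4.3.

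\begin{theorem}
For any real initial data and all sufficiently large $|t|$, the maximum is attained by the term with $A_\Gamma$. Moreover, $\speed_i^-=\speed_{i^*}^+$.
\end{theorem}
\begin{proof}
Choose algebraically independent $u_v>0$. The substitution $x_v=u_vq^{\tau_v}$ embeds $\Q(\x)$ in the Hahn field of series in $q^{-1}$ with real exponents. The $T$-system has no subtractions, so $\tt_v(t)$ is the degree of $T_v(t)$ in $q$.

Apply Lemma~\ref{lem:rec}(b) to one vertex after another, passing to a subprogression each time. We obtain an arithmetic progression tending to $+\infty$ along which $\Sigma_i$ is affine. As in \eqref{eq:convex}, the second difference of $\Sigma_i$ is
\[\sum_{v\in C_i,\ \e_v\not\equiv t}\delta(v)\big[(A_\Delta\tt(t)-A_\Gamma\tt(t))_v\big]_+\ge0.\]
A convex sequence that is affine along an arithmetic progression is eventually affine. So every summand vanishes for $t\gg0$. The same argument works for $t\ll0$.

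By \eqref{eq:cox}, we now have $\tt_v(t)=\kappa_v\speed_i^\pm|t|+O(1)$ as $t\to\pm\infty$. Extend the embedding to the functions $\xi^\nu$, and let $\sigma(\nu)$ be the degree of $\xi^\nu$. By Lemma~\ref{lem:rec}(b) and Corollary~\ref{cor:sym},
\[D\kappa_v\speed_i^-=\max_{\nu\in S_v}\sigma(-\nu)=\max_{\nu\in S_{v^*}}\sigma(\nu)=D\kappa_{v^*}\speed_{i^*}^+.\]
Since $\kappa_v=\kappa_{v^*}$, the proof is complete.
\end{proof}

\part{Traces of monodromies.}\label{part:traces}

\section{Moduli spaces of local systems}

Let $G$ be a split semisimple group of adjoint type with maximal torus $\mathsf H$. Let $\SS$ be a closed oriented surface with at least two points removed, of negative Euler characteristic. A closed curve is \emph{essential} if it cannot be homotoped to a point or into a puncture. The space $\mathcal X_{G,\SS}$ parametrizes $G$-local systems on $\SS$ with an invariant flag at each puncture. We use the following facts.
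\begin{enumerate}
\item[(X1)] The space $\mathcal X_{G,\SS}$ has a cluster Poisson structure, so it is described by seeds with $K=N$. Mapping classes act by cluster automorphisms. A decorated ideal triangulation gives a seed in which each coordinate depends only on the flags at the corners of one triangle or of two adjacent triangles \cite{FG,GS2}.
\item[(X2)] There is a reddening sequence. The Donaldson--Thomas transformation applies the involution $*$ of $G$ and replaces the flag at each puncture by the opposite invariant flag \cite{GS1,GS2}. Up to taking the inverse, it is the composite of $z^k\mapsto z^{-k}$ with the automorphism $\Psi:f\mapsto f_p$, where $p$ lies in the negative orthant.
\item[(X3)] At positive points, the monodromy along an essential curve is conjugate to a regular element of $\mathsf H(\R_{>0})$. The positive points include the Fuchsian representations composed with the principal embedding of $PGL_2$ \cite{FG}.
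\end{enumerate}

For a weight $\mu$ of $\mathsf H$, consider the class function on $G$ whose restriction to $\mathsf H$ is the sum over the Weyl orbit of $\mu$. Let $m_\mu(\gamma)$ be its value on the monodromy along $\gamma$.

\begin{theorem}\label{thm:trace}
For every essential closed curve $\gamma$, simple or not, $m_\mu(\gamma)$ is theta positive. Hence the trace of the monodromy along $\gamma$, in any finite-dimensional representation of $G$, is a Laurent polynomial with nonnegative integer coefficients in every cluster.
\end{theorem}

The second claim follows from the first because a character is a sum of orbit sums. We prove the first claim in the next two sections.

\section{Simple curves}\label{sec:simple}

We need the Hadamard quotient theorem \cite{vdP,Ru}. Let $a_n$ and $b_n\ne0$, $n\ge0$, be linear recurrence sequences over a field of characteristic zero. If all $a_n/b_n$ lie in one finitely generated ring, then they form a linear recurrence sequence.

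Let $\gamma$ be simple, and let $\phi$ be the Dehn twist along $\gamma$. Let $\mathcal L$ be the generic framed local system. Over a finite extension of $\F$, diagonalize its monodromy along $\gamma$ to an element $\xi\in\mathsf H$. The group $\pi_1(\SS)$ is free, and nontrivial word maps on $G$ are dominant \cite{Bo}. So $\nu\mapsto\xi^\nu$ is injective on the weight lattice of $\mathsf H$.

For $u\in\mathsf H$, let $\mathcal L_u$ be obtained by cutting $\mathcal L$ along $\gamma$ and regluing with $u$. For a theta function $f$, the rational function $R_f(u)=f(\mathcal L_u)$ is regular at each $\xi^n$. With a suitable direction of the twist, $R_f(\xi^n)=\phi^nf$. So $\phi^nf$ is a quotient of two linear recurrence sequences, and it lies in $\Z[K]$.

By the quotient theorem, the matrix $(\phi^{n+j}f)_{n,j\ge0}$ has finite rank. Applying negative powers of $\phi$ gives the same bound for $n,j\in\Z$. Thus $\phi$ is integrable. By Lemma~\ref{lem:rec}(c), the roots of $f$ have the form $\xi^\nu$. Uniqueness of the expression $\sum c_\rho(n)\rho^n$ then shows that $R_f$ is a Laurent polynomial in $u$ whose exponents are exactly these $\nu$.

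We claim that these exponents, over all $f$, span a sublattice of finite index. Otherwise all $R_f$ are constant on a subtorus of positive dimension. The theta functions generate a subfield of finite index in $\F$, so infinitely many $\mathcal L_u$ are isomorphic to $\mathcal L$. Such an isomorphism restricts to automorphisms of $\mathcal L$ on the components of $\SS\setminus\gamma$, and these determine $u$. Each component has a nonabelian fundamental group. So these automorphism groups are trivial at Fuchsian points, and hence finite at the generic point. This is a contradiction.

By Theorem~\ref{thm:main}, we can now identify $P_\Q$ with the rational weight space of $\mathsf H$, in such a way that $\xi^\nu=\zeta_\nu\lambda^\nu$ for roots of unity $\zeta_\nu$. The Galois group acts on $\xi$ through the Weyl group of $G$. So $m_\mu(\gamma)$ is a sum of Galois orbit sums $\sum_{\nu'\in W\nu}\xi^{\nu'}\in\F$, where we may take $\nu$ dominant. Such a sum has leading term $\zeta_\nu z^\nu$. Therefore $\nu\in K$, and the sum equals $\zeta_\nu\th_\nu$. It is positive at positive points by (X3), so $\zeta_\nu=1$. This proves Theorem~\ref{thm:trace} for simple curves.

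\section{Coverings}

Covering spaces are also used in \cite{MQ}, for the group $PGL_2$. The next lemma rests on the uniqueness of factorizations that underlies \cite[Theorem 1.17]{GHKK}.

\begin{lemma}\label{lem:cover}
Consider two seeds with reddening sequences, on lattices $\widetilde K=\widetilde N$ and $K=N$. Let $\pi:\widetilde K\to K$ be a linear map that sends each $\tilde e_j$ to some $e_i$, and put $\iota(z^k)=z^{\pi k}$. If $\iota\widetilde\Psi=\Psi\iota$, then $\iota$ takes theta functions to theta positive elements.
\end{lemma}
\begin{proof}
Let $p$ be generic. Then $\tilde p=p\circ\pi$ is generic too. Write $\Psi=ba$, where $a$ is the composite from the positive orthant to $p$, and $b$ is the composite from $p$ to the negative orthant. Using straight paths, we see that $a$ involves only walls with $p(\beta)<0$, and $b$ only walls with $p(\beta)>0$. Write $\widetilde\Psi=\tilde b\tilde a$ in the same way, using $\tilde p$. The hypothesis becomes
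\[b^{-1}\iota\,\tilde b=a\,\iota\,\tilde a^{-1}.\]
Apply both sides to $z^k$. On the left we get $z^{\pi k}$ plus terms $z^{\pi k+\beta}$ with $p(\beta)>0$. On the right we get $z^{\pi k}$ plus terms with $p(\beta)<0$. So both sides equal $\iota$, and $a\iota=\iota\tilde a$.

It follows that $(\iota\tilde\th_k)_p=\iota\big((\tilde\th_k)_{\tilde p}\big)$ has nonnegative integer coefficients for every generic $p$. The pointed series $\iota\tilde\th_k$ has a formal expansion $\sum a_g\th_g$. By Lemma~\ref{lem:coef}, all $a_g$ are nonnegative integers. There is no cancellation in this sum, and $\iota\tilde\th_k$ is a Laurent polynomial, so the sum is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
By a theorem of Scott \cite{Sc}, there is a finite cover $\widetilde\SS\to\SS$ in which $\gamma$ lifts to a simple closed curve $\tilde\gamma$. This curve is essential. Pulling back framed local systems gives a map $\mathcal X_{G,\SS}\to\mathcal X_{G,\widetilde\SS}$. Let $\iota$ be the induced map on functions, so that $m_\mu(\gamma)=\iota\,m_\mu(\tilde\gamma)$.

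Lift a decorated triangulation of $\SS$ to $\widetilde\SS$. By (X1), $\iota$ sends each coordinate to a coordinate. The involution $*$ commutes with pullback. So does the passage to opposite flags, since a power of a generic element of $G$ has the same invariant flags as the element itself. By (X2), $\iota\widetilde\Psi=\Psi\iota$.

The function $m_\mu(\tilde\gamma)$ is theta positive by Section~\ref{sec:simple}. By Lemma~\ref{lem:cover}, so is $m_\mu(\gamma)$.
\end{proof}

\section{Conjectures}

The reddening sequence enters Part~\ref{part:general} only through Theorem~\ref{thm:GHKK}(3). We expect that positivity does not depend on it.

\begin{conjecture}
For an integrable cluster automorphism of an arbitrary seed, the recurrences of all sufficiently divisible powers are totally positive.
\end{conjecture}

Our method does not apply when all components of both $\Gamma$ and $\Delta$ are affine, the case classified in \cite{GP2}. There we expect linear recurrences to be replaced by bilinear ones of Somos type.

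\begin{conjecture}
For such a quiver, each vertex $v$, and sufficiently divisible $D$, the matrix with entries $T_v(\e_v+D(i+j))\,T_v(\e_v+D(i-j))$, $i,j\in\Z$, has finite rank over $\Q(\x)$.
\end{conjecture}

\end{document}
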